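\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{probl}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\renewcommand{\rho}{\varrho}
\renewcommand{\phi}{\varphi}
\renewcommand{\P}{\mathcal P}
\renewcommand{\L}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\Cell}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\Er}{E_{\le\rho}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sharp Incidence Bounds for Proper $d$--dimensional Sets\\
and the Sum of Squares of Cell Complexities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We extend Elekes's incidence bound for proper 3--dimensional point sets to every
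dimension, with no loss and for curves that need not be algebraic. The main step
is that the squares of the cell complexities in an arrangement of $n$ hyperplanes
in $\R^d$ add up to $O(n^d)$. This removes the logarithmic factor from a theorem
of Aronov, Matou\v sek and Sharir.
\end{abstract}

\section{Introduction}

\subsection{The Szemer\'edi--Trotter bound and proper $d$--dimensional sets}

A line or a curve is \emph{$k$--rich} if it contains at least $k$ points of a given
finite set. We always assume $k\ge2$.

\begin{prop}[Szemer\'edi--Trotter \cite{ST}]
A set of $N$ points in the plane has $O(N^2/k^3+N/k)$ $k$--rich lines.
\end{prop}

This bound remains valid in $\R^d$, and it remains sharp, because the extremal
sets can be placed in a plane. Elekes \cite{El} excluded such examples as follows.

\begin{defn}
A set $H$ of hyperplanes \emph{cuts $\P\subset\R^d$ into singletons} if the points
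of $\P$ lie in distinct open cells of the arrangement of $H$. A set of $N$ points
is \emph{proper $d$--dimensional up to a factor $C$} if some $H$ with
$|H|\le CN^{1/d}$ cuts it into singletons.
\end{defn}

He proved that a proper 3--dimensional set has $O(N^2/k^4)$ $k$--rich lines. His
main lemma says that, for $n$ planes in $\R^3$, only $O(\rho^3n^3)$ pairs of cells
are separated by at most $\rho$ planes. His paper closes with two problems: are the
corresponding bounds in $\R^d$ equal to $O(N^2/k^{d+1})$ and $O(\rho^dn^d)$?
We show that both answers are affirmative.

\subsection{The main result}

By a \emph{curve} we mean the image of an interval under a continuous injective
map. Given $\P$ and $H$, a family of curves is \emph{$s$--admissible} if each curve
meets each $h\in H$ in at most $s$ points, and any two points of $\P$ lie on at most
$s$ of the curves. Straight lines that meet $\P$ form a 1--admissible family.

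\begin{thm}[Main Theorem]\label{Main}
Let $d\ge2$, let $\P\subset\R^d$ be a set of $N$ points cut into singletons by at
most $CN^{1/d}$ hyperplanes, and let $\Gamma$ be an $s$--admissible family of
curves. Then
\begin{enumerate}[(i)]
\item the number of $k$--rich curves in $\Gamma$ is $O(N^2/k^{d+1})$;
\item these curves have $O(N^2/k^d)$ incidences with $\P$;
\item any $M$ curves of $\Gamma$ have
\[
O\Bigl(\min\bigl\{M+N^{2/(d+1)}M^{d/(d+1)},\ N^{1/d}M\bigr\}\Bigr)
\]
incidences with $\P$.
\end{enumerate}
All three bounds are sharp, already for straight lines.
\end{thm}

Here the implied constants depend on $d$, $C$ and $s$. Outside this theorem and its
proof they depend on $d$ only.

For straight lines we also drop the properness assumption, and find the right order
of magnitude in all three parameters.

\begin{thm}\label{Lines}
If $N$ points of $\R^d$, $d\ge2$, are cut into singletons by $n\ge1$ hyperplanes,
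then the number of $k$--rich lines is
\[
O\biggl(\frac Nk+\sum_{e=2}^d\frac{N\min\{N,n^e\}}{k^{e+1}}\biggr).
\]
This is sharp whenever $k\le\min\{N,a\}$ and $N\le a^d$, where
$a=\lfloor n/d\rfloor+1$.
\end{thm}

The bound $O(N^2/k^{d+1})$ for lines was proved by Solymosi and Vu \cite{SV} for
homogeneous sets. Following Guth and Katz \cite{GK}, the polynomial method was
applied to rich lines in higher dimensions by Dvir and Gopi \cite{DG}, Hablicsek and
Scherr \cite{HS} and Zahl \cite{Za}. The strongest results in this direction are
those of Walsh \cite{Wa1,Wa2}. Theorem~\ref{Lines} is a short deduction from two of
his theorems, so the case of straight lines in Theorem~\ref{Main} may be regarded
as implicit in his work. That approach needs algebraic curves, and it does not
address Elekes's second problem. Our proof of Theorem~\ref{Main} is elementary and
rests on the next result.

\subsection{The sum of squares of cell complexities}

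Let $f(\Cell)$ be the number of faces, of all dimensions, of a cell $\Cell$ in an
arrangement of $n$ hyperplanes in $\R^d$. Aronov, Matou\v sek and Sharir \cite{AMS}
proved that
\[
\sum_\Cell f(\Cell)^2=O\bigl(n^d\log^{\lfloor d/2\rfloor-1}n\bigr).
\]
Aronov and Sharir \cite{AS} gave another proof, and showed that for $d\ge4$ any $M$
cells have $O(M^{1/2}n^{d/2}\log^{(\lfloor d/2\rfloor-2)/2}n)$ faces in total. To our
knowledge these are the best previous bounds. Combined with random sampling, the
first one gives Theorem~\ref{Main}(i) with an extra factor
$\log^{\lfloor d/2\rfloor-1}k$. We remove the logarithms.

\begin{thm}\label{Squares}
For every $d$ and every arrangement of $n\ge1$ hyperplanes in $\R^d$,
\[
\sum_\Cell f(\Cell)^2=O(n^d).
\]
Consequently any $M$ cells have $O(M^{1/2}n^{d/2})$ faces in total.
\end{thm}

The first bound is optimal, since a simple arrangement has $\Omega(n^d)$ cells.
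Section~\ref{Lower} contains the other lower bounds. In Section~\ref{Arr} we prove
Theorem~\ref{Squares} and the Main Lemma~\ref{MainLemma}, which solves Elekes's
second problem. Theorems~\ref{Main} and~\ref{Lines} are proved in
Section~\ref{Proofs}.

\section{Lower bounds}\label{Lower}

All examples come from the lattice $\{1,\dots,a\}^d$, which is cut into singletons
by $d(a-1)$ hyperplanes. The first two are those of \cite{SV,El}.

\begin{exa}\label{Grid}
For $e\ge2$ and $2\le k\le a$, the lattice $\{1,\dots,a\}^e$ has
$\Omega(a^{2e}/k^{e+1})$ $k$--rich lines. Hence Theorem~\ref{Main}(i) and (ii) are
sharp.
\end{exa}

\begin{proof}
If $k>a/8$, the lines parallel to an axis suffice. Otherwise put
$b=\lfloor a/(2k)\rfloor$. There are $\Omega(b^e)$ vectors $u\in\{1,\dots,b\}^e$
with $u_1\ge b/2$ and $\gcd(u_1,u_2)=1$, and they have distinct directions. For
$x\in\{1,\dots,\lfloor a/2\rfloor\}^e$, the line $x+\R u$ contains at least $k$ and
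at most $2a/b+1=O(k)$ points of the lattice. This gives $\Omega(b^ea^e/k)$ distinct
lines.
\end{proof}

\begin{exa}
Theorem~\ref{Main}(iii) is sharp for $N=a^d$ and every $M$. If $M\le a^{d-1}$, take
lines parallel to an axis. Otherwise let
$k=\lfloor\gamma(N^2/M)^{1/(d+1)}\rfloor\le a$, with a small constant $\gamma>0$.
If $k\ge2$, Example~\ref{Grid} supplies $M$ lines that are $k$--rich. If $k<2$, take
any $M$ lines that meet the lattice.
\end{exa}

\begin{exa}
Theorem~\ref{Lines} is sharp in the stated range. It suffices to attain the largest
term with at most $N$ points of $\{1,\dots,a\}^d$, and we may replace $n$ by $a$ in
the bound. If $N<k^2$, the largest term is $N/k$, and we take $\lfloor N/k\rfloor$
parallel rows of $k$ points. If $N\ge k^2$, the term with $e=2$ is at least $N/k$,
so the largest term belongs to some $e\ge2$ with $\min\{N,a^e\}\ge k^e$. For
$N\ge a^e$ take $\lfloor N/a^e\rfloor$ parallel copies of $\{1,\dots,a\}^e$. For
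$N<a^e$ take one $e$--dimensional lattice of side $\lfloor N^{1/e}\rfloor$. In both
cases apply Example~\ref{Grid}.
\end{exa}

\section{Arrangements of hyperplanes}\label{Arr}

\subsection{Distances and corners}

To avoid unbounded cells we work with cones. A \emph{generic arrangement of
dimension $d$} is a set $H$ of $n\ge d+1$ hyperplanes through the origin of
$\R^{d+1}$, any $d+1$ of which have only the origin in common. Fix a linear form for
each $h\in H$. Every nonzero point then has a sign vector in $\{-,0,+\}^H$, and the
points with a given sign vector form a \emph{face}. \emph{Cells} are the faces with
no zero sign, and \emph{vertices} are those with $d$ zero signs. The closure of a
cell is the cone over a simple $d$--polytope, and we identify the two when counting
faces.

The \emph{distance} of two faces is the number of places where their sign vectors
differ. This is a metric. For two cells it counts the hyperplanes that separate
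them, and a cell is within distance $d$ of each of its own faces.

For $S\subset H$ with $|S|=i\le d$, let $L_S=\bigcap_{h\in S}h$, with
$L_\emptyset=\R^{d+1}$. The set $H\setminus S$ induces a generic arrangement of
dimension $d-i$ in $L_S$. We say that $S$ \emph{touches} a cell $\Cell$ if some
point of $L_S$ has the same signs as $\Cell$ on $H\setminus S$. By genericity, this
happens exactly when the closure of $\Cell$ contains a nonzero point of $L_S$. The
points of $L_S$ with these signs form a face $\Cell_S$ of $\Cell$, of codimension
$i$. Let $\phi_i(\Cell)$ be the number of $i$--element sets touching $\Cell$.

\begin{defn}
A \emph{corner of order $i$} is a pair $(\Cell,S)$ where $|S|=i$ and $S$ touches
$\Cell$. Two corners $(\Cell,S)$ and $(\Cell',S)$, with the same $S$, are
\emph{parallel} if no $h\in S$ separates $\Cell$ from $\Cell'$. A set of corners is
\emph{$r$--separated} if $\dist(\Cell,\Cell')\ge r$ for any two distinct parallel
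members $(\Cell,S)$ and $(\Cell',S)$.
\end{defn}

The corners with a given $S$ fall into at most $2^{|S|}$ parallel classes. Parallel
corners satisfy $\dist(\Cell_S,\Cell'_S)=\dist(\Cell,\Cell')$.

\begin{lem}[see Seidel \cite{Se}]\label{Simple}
The number of faces of a simple $e$--polytope, $e\ge1$, is at most $2^{e+1}$ times
the number of its faces of codimension $\lfloor e/2\rfloor$.
\end{lem}

\begin{proof}
Fix a generic height function. At each vertex, some $\lceil e/2\rceil$ edges all go
up or all go down. They span a face of codimension $\lfloor e/2\rfloor$ in which the
vertex is the lowest or the highest one. So there are at most twice as many vertices
as such faces. Each face contains a vertex, and each vertex lies in $2^e$ faces.
\end{proof}

It is therefore enough to study
\[
Q(H)=\sum_\Cell\phi_{\lfloor d/2\rfloor}(\Cell)^2 .
\]
We write $(Q_d)$ for the statement that $Q(H)=O(|H|^d)$ for all generic arrangements
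of dimension $d$.

\subsection{Pairs of faces of small codimension}

The next lemma uses the deletion argument of \cite{ESS,AMS}.

\begin{lem}\label{Deletion}
Let $d\ge2$ and assume $(Q_{d-1})$. If $i+j\le d-1$, then every generic arrangement
of dimension $d$ satisfies $\sum_\Cell\phi_i(\Cell)\phi_j(\Cell)=O(n^d)$.
\end{lem}

\begin{proof}
The sum counts the triples $(\Cell,S,S')$ such that $|S|=i$, $|S'|=j$, and both sets
touch $\Cell$. Let $\tau(n)$ be its maximum for $n$ hyperplanes, and let $n\ge d+2$.

Fix $h\in H$. Map each triple with $h\notin S\cup S'$ to $(\Cell^-,S,S')$, where
$\Cell^-$ is the cell of $H\setminus\{h\}$ containing $\Cell$. The image is a triple
of $H\setminus\{h\}$, and it has at most two preimages. If it has two, then $S$ and
$S'$ touch both halves of $\Cell^-$. By convexity they then touch the cell
$\Cell^-\cap h$ of the arrangement induced in $h$. By $(Q_{d-1})$ and
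Lemma~\ref{Simple}, this happens for $O(n^{d-1})$ images. So at most
$\tau(n-1)+O(n^{d-1})$ triples have $h\notin S\cup S'$.

Each triple avoids at least $n-d+1$ hyperplanes. Summing over $h$ gives
$(n-d+1)\tau(n)\le n\bigl(\tau(n-1)+O(n^{d-1})\bigr)$, that is,
\[
\tau(n)\Big/\binom n{d-1}\le\tau(n-1)\Big/\binom{n-1}{d-1}+O(1).
\]
Hence $\tau(n)=O(n^d)$.
\end{proof}

For odd $d$ this already gives $(Q_d)$. For $d=2m$ we need $i=j=m$, where the same
recurrence loses a logarithm. The rest of the work is about this case.

\subsection{Two cells}

In the plane, two cells are touched by a bounded number of common lines (compare
Canham \cite{Ca}). We need a substitute in dimension $d=2m$. Let $\beta_r(\Cell)$
be the number of $(m-1)$--element sets that touch some cell at distance less than
$r$ from $\Cell$.

\begin{lem}\label{Two}
Let $d=2m\ge2$ and $0<\dist(\Cell,\Cell')<r$. The number of $m$--element sets $S$
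for which $(\Cell,S)$ and $(\Cell',S)$ are parallel corners is
\[
\text{\rm(a)}\quad O\bigl(r\,\phi_{m-1}(\Cell)\bigr),\qquad\qquad
\text{\rm(b)}\quad O\bigl(\beta_r(\Cell)\bigr).
\]
\end{lem}

\begin{proof}
Let $\Sigma\ne\emptyset$ be the set of hyperplanes separating $\Cell$ from $\Cell'$,
and let $H'=H\setminus\Sigma$. The sets $S$ in question lie in $H'$. If $|H'|\le d$
there are $O(1)$ of them, so assume $|H'|>d$. For each such $S$, take a segment
from a point of $\Cell_S$ to a point of $\Cell'_S$. It lies in $L_S$, crosses every
hyperplane of $\Sigma$, and misses every hyperplane of $H'\setminus S$. In
particular it misses the origin.

(a) The first point where the segment meets a hyperplane $h\in\Sigma$ is in the
closure of $\Cell$. So $S\cup\{h\}$ touches $\Cell$, and $S$ defines a face of the
facet $\Cell_{\{h\}}$. This facet is a simple $(2m-1)$--polytope with at most
$\phi_{m-1}(\Cell)$ faces of codimension $m-1$. By Lemma~\ref{Simple} it has
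$O(\phi_{m-1}(\Cell))$ faces in all. Now sum over $h\in\Sigma$.

(b) Fix one $h\in\Sigma$, and let $\K$ be the cell of $H'$ containing $\Cell$ and
$\Cell'$. Then $\K\cap h$ is a cell of the generic arrangement of dimension $2m-1$
that $H'$ induces in $h$. The point where the segment crosses $h$ shows that $S$
touches $\K\cap h$. By Lemma~\ref{Simple}, there are $O(\phi_{m-1}(\K\cap h))$ such
sets $S$.

Let $S'\subset H'$ be an $(m-1)$--element set touching $\K\cap h$. Then $S'$ touches
$\K$. A point of $\K_{S'}$ lying on no hyperplane of $\Sigma$ shows that $S'$ touches
a cell $\D\subset\K$ of $H$. Since $\dist(\Cell,\D)\le|\Sigma|<r$, we get
$\phi_{m-1}(\K\cap h)\le\beta_r(\Cell)$.
\end{proof}

\subsection{Neighborhoods}

We use a standard lower bound and a standard upper bound for the number of nearby
vertices.

\begin{lem}[see Welzl \cite{We}]\label{Ball}
In a generic arrangement of dimension $e\ge0$ with $n$ hyperplanes, let
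$1\le q\le n-e$ be an integer. Then at least $q^e/e!$ vertices lie within distance
$eq$ of any given cell.
\end{lem}

\begin{proof}
For $e=0$ the cell is itself a vertex. For $e\ge1$, join a point $x$ of the cell to
$-x$ by a generic half circle centered at the origin. It crosses all hyperplanes,
one at a time. The first $q$ crossings lie in faces within distance $q$ of the cell,
and these are cells of the arrangements induced in $q$ different hyperplanes. By
induction, each of these hyperplanes contains at least $q^{e-1}/(e-1)!$ vertices
within distance $eq$ of the cell. A vertex is counted at most $e$ times.
\end{proof}

Let $Z=Z(d,n)$ be the least number $Z\ge1$ such that $Q(R)\le Z|R|^d$ for all generic
arrangements $R$ of dimension $d$ with at most $n$ hyperplanes. It is finite, and
$(Q_d)$ says that it is bounded in $n$. In the next two lemmas $H$ is generic of
dimension $d$, and $|H|=n$.

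\begin{lem}\label{Sampling}
For $\rho\ge1$, the number of ordered pairs of vertices at distance at most $\rho$ is
$O(Z\rho^dn^d)$.
\end{lem}

\begin{proof}
We use the sampling method of Clarkson and Shor \cite{CS}. There are $2\binom nd$
vertices, so we may assume $\rho\le n/2$. Put each hyperplane into $R$ independently
with probability $p=1/(2\rho)$. Say that a pair $(v,w)$ at distance at most $\rho$
\emph{survives} if $R$ contains all hyperplanes through $v$ or $w$, and none on
which $v$ and $w$ have opposite nonzero signs. This has probability at least
$p^{2d}(1-p)^\rho\ge p^{2d}/2$.

If $|R|>d$, a surviving pair consists of vertices of a common cell of $R$. By
Lemma~\ref{Simple} there are $O(Z|R|^d)$ such pairs. If $|R|\le d$, at most four
pairs survive. Since $pn\ge1$, the expectation of $|R|^d$ is $O((pn)^d)$. Hence the
number of pairs is $O(p^{-2d}Z(pn)^d)=O(Z\rho^dn^d)$.
\end{proof}

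\begin{lem}\label{Count}
Let $d\ge2$, $n\ge2d$ and $1/4\le r\le2n$. Let $\G$ and $\G'$ be $r$--separated sets
of corners of orders $i$ and $j$, respectively. Then the number of pairs
$\bigl((\Cell,S),(\Cell',S')\bigr)\in\G\times\G'$ with $\dist(\Cell,\Cell')\le8r$ is
\[
O\bigl(Z\,r^{\,i+j-d}\,n^d\bigr).
\]
\end{lem}

\begin{proof}
We give each corner $(\Cell,S)\in\G$ a set of $\Omega(r^{d-i})$ vertices at distance
$O(r)$ from $\Cell$, so that no vertex is used more than $4^d$ times.

If $r<3d$, take a single vertex of $\Cell_S$. This works because a vertex belongs to
$2^d$ cells and lies on $2^d$ subspaces $L_S$.

If $r\ge3d$, take all vertices in $L_S$ within distance $r/3$ of $\Cell_S$. There are
$\Omega(r^{d-i})$ of them, by Lemma~\ref{Ball} applied in $L_S$ with
$q=\lfloor r/(3d)\rfloor\le n-d$. Parallel corners of $\G$ receive disjoint sets. So
a vertex is used at most $2^d$ times for each of the $2^d$ subspaces $L_S$ containing
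it.

Do the same for $\G'$. Each pair to be counted now produces $\Omega(r^{2d-i-j})$
pairs of vertices at distance $O(r)$, and no pair of vertices is produced more than
$16^d$ times. By Lemma~\ref{Sampling} there are $O(Zr^dn^d)$ such pairs of vertices.
\end{proof}

\subsection{The sum of squares}

\begin{prop}\label{Qd}
The statement $(Q_d)$ holds for every $d\ge1$.
\end{prop}

The idea is to thin out the cells at the distance scales $1,2,4,\dots$. A cell is
discarded either because it has many larger neighbors, or because it shares most of
its corners with larger neighbors. The total cost of the discarded cells will be at
most $(Z/2+O(1))n^d$.

\begin{proof}
We use induction on $d$. For $d=1$ there are $2n$ cells and $\phi_0=1$. For odd
$d\ge3$ apply Lemma~\ref{Deletion} with $i=j=(d-1)/2$. So let $d=2m$, and write
$\phi=\phi_m$. Lemma~\ref{Deletion} gives
\begin{equation}\label{mixed}
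\sum_\Cell\phi(\Cell)\,\phi_{m-1}(\Cell)=O(n^d).
\end{equation}
We must bound $Z(d,n)$ independently of $n$. We may assume $Z>1$. Choose an
arrangement $H$ attaining $Z$, and replace $n$ by $|H|$, which does not change $Z$.
Thus $Q(H)=Zn^d$. We may also assume $n\ge2d$.

Order the cells linearly so that $\phi$ is nondecreasing. The word \emph{larger}
will refer to this order. Put
\[
r_t=2^{t-2},\qquad A_t=K(t+1)^2\qquad(t=0,1,2,\dots),
\]
where the positive integer $K$ will be chosen at the end. No implied constant below
depends on $K$ or $t$. Let $T$ be the least index with $r_T>n$, so that
$1/4\le r_t\le2n$ for $0\le t\le T$.

\medskip\noindent\textbf{The construction.}
We define families of cells $\F_0\supset\F_1\supset\dots\supset\F_T$ such that
\begin{equation}\label{sparse}
\begin{gathered}
\text{each }\Cell\in\F_t\text{ has fewer than }A_t\text{ larger members of }\F_t\\
\text{at distance less than }4r_t .
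\end{gathered}
\end{equation}
Let $\F_0$ consist of all cells. Since $4r_0=1$, it satisfies \eqref{sparse}.

Suppose $\F_t$ is given. A corner $(\Cell,S)$ of order $m$ with $\Cell\in\F_t$ is
\emph{shared} if it is parallel to a corner $(\Cell',S)$, where $\Cell'\in\F_t$ is
larger than $\Cell$ and $\dist(\Cell,\Cell')<r_t$. Otherwise it is \emph{private}.
Of two distinct cells one is the larger, so the private corners form an
$r_t$--separated set.

A cell $\Cell\in\F_t$ is \emph{good} if at least half of its $\phi(\Cell)$ corners of
order $m$ are private, and \emph{bad} otherwise. A good cell is \emph{crowded} if at
least $A_{t+1}$ larger good cells lie at distance less than $8r_t=4r_{t+1}$ from it.
For $t<T$, let $\F_{t+1}$ consist of the good cells that are not crowded. It
satisfies \eqref{sparse}.

Every cell is crowded at some stage $t<T$, or bad at some stage $t\le T$, or good at
stage $T$. We estimate these three contributions to $Q(H)$.

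\medskip\noindent\textbf{Crowded cells.}
At stage $t$, the definition of a crowded cell gives
\[
A_{t+1}\sum_{\Cell\text{ crowded}}\phi(\Cell)^2\le
\sum_{\substack{\Cell,\Cell'\text{ good}\\ \dist(\Cell,\Cell')<8r_t}}
\phi(\Cell)\phi(\Cell').
\]
The right side is at most four times the number of ordered pairs of private corners
whose cells are within distance $8r_t$. Lemma~\ref{Count} with $i=j=m$ yields
\begin{equation}\label{crowded}
\sum_{\Cell\text{ crowded}}\phi(\Cell)^2=O\bigl(Zn^d/A_{t+1}\bigr).
\end{equation}

\medskip\noindent\textbf{Bad cells.}
By \eqref{sparse}, a bad cell $\Cell$ shares more than half of its corners of order
$m$ with fewer than $A_t$ cells. So Lemma~\ref{Two} gives both
\begin{equation}\label{both}
\phi(\Cell)=O\bigl(A_tr_t\,\phi_{m-1}(\Cell)\bigr)\qquad\text{and}\qquad
\phi(\Cell)=O\bigl(A_t\,\beta_{r_t}(\Cell)\bigr).
\end{equation}
The first estimate and \eqref{mixed} imply
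\begin{equation}\label{bad1}
\sum_{\Cell\text{ bad}}\phi(\Cell)^2=O(A_tr_tn^d).
\end{equation}

For large $t$ we need the second estimate. Color $\F_t$ greedily, starting with the
largest cell. By \eqref{sparse}, $A_t$ colors suffice to keep cells of equal color
at distance at least $4r_t$. Fix a color class $\mathcal E$, and let $\G$ be the set
of all corners of order $m$ of its cells. For each $\Cell\in\mathcal E$ and each of
the $\beta_{r_t}(\Cell)$ sets $S'$ counted for it, choose one corner $(\D,S')$ with
$\dist(\Cell,\D)<r_t$. Let $\G'$ be the set of chosen corners.

Two choices with the same $S'$ come from different members of $\mathcal E$, so their
cells are more than $2r_t$ apart. Thus the chosen corners are distinct, and both $\G$
and $\G'$ are $r_t$--separated. Lemma~\ref{Count} with $i=m$ and $j=m-1$ yields
\[
\sum_{\Cell\in\mathcal E}\phi(\Cell)\,\beta_{r_t}(\Cell)=O(Zn^d/r_t).
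\]
Summing over the colors and using \eqref{both}, we obtain
\begin{equation}\label{bad2}
\sum_{\Cell\text{ bad}}\phi(\Cell)^2=O\bigl(A_t^2Zn^d/r_t\bigr).
\end{equation}

\medskip\noindent\textbf{The last stage.}
All distances are less than $r_T$, so no two distinct private corners are parallel at
stage $T$. Hence there are at most $2^m\binom nm$ private corners, and
\begin{equation}\label{last}
\sum_{\Cell\text{ good}}\phi(\Cell)^2\le
\Bigl(\sum_{\Cell\text{ good}}\phi(\Cell)\Bigr)^2=O(n^{2m})=O(n^d).
\end{equation}

\medskip\noindent\textbf{Summation.}
Let $t_0\ge0$ be arbitrary. Add up \eqref{crowded} and \eqref{last}, together with
\eqref{bad1} for $t\le t_0$ and \eqref{bad2} for $t>t_0$. After division by $n^d$ we
get
\[
Z\le c\,\biggl(1+\sum_{t\le t_0}A_tr_t\biggr)
+cZ\sum_{t\ge1}\frac1{A_t}+cZ\sum_{t>t_0}\frac{A_t^2}{r_t},
\]
where $c$ depends only on $d$. Both infinite series converge. First choose $K$ so that
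$c\sum_{t\ge1}1/A_t\le1/4$. Then choose $t_0$ so that
$c\sum_{t>t_0}A_t^2/r_t\le1/4$. Both choices depend only on $d$. We arrive at
$Z\le O(1)+Z/2$, and so $Z=O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Squares}]
Add $d+1$ hyperplanes bounding a simplex whose interior meets every face of the
arrangement. The closure of each cell $\Cell$ meets this simplex in a polytope with
at least $f(\Cell)$ faces. Perturb all hyperplanes into general position. If the
perturbation is small enough, none of these polytopes loses faces, because the face
numbers of polytopes are lower semicontinuous in the Hausdorff metric
\cite[Section~5.3]{Gr}. Now identify $\R^d$ with $\{x_{d+1}=1\}\subset\R^{d+1}$ and
replace each hyperplane by its linear span. The result is a generic arrangement, to
which Proposition~\ref{Qd} and Lemma~\ref{Simple} apply. The bound for $M$ cells
follows by the Cauchy--Schwarz inequality.
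\end{proof}

\subsection{Graphs of short distances}

For an arbitrary arrangement of $n$ hyperplanes in $\R^d$, let $\Er$ be the set of
pairs of distinct cells that are separated by at most $\rho$ hyperplanes.

\begin{lem}[Main Lemma]\label{MainLemma}
For every $d$ and every $\rho>0$ we have $|\Er|=O(\rho^dn^d)$.
\end{lem}

\begin{proof}
We may assume $\rho\ge1$ and $n>d$. Choose a point in each cell. Pass to $\R^{d+1}$
as above, and perturb the arrangement to a generic one without changing the sign
vectors of the chosen points. Assign to each cell one of its vertices. Every vertex
is used at most $2^d$ times, and each pair in $\Er$ gives a pair of vertices at
distance at most $\rho+2d$. Apply Lemma~\ref{Sampling}, where now $Z=O(1)$.
\end{proof}

For large $n$ the bound is attained, throughout the range $1\le\rho\le n$, by the
hyperplanes that cut a cube lattice into singletons.

\section{Proof of the Main Theorem}\label{Proofs}

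\subsection{Admissible curves}

Given the Main Lemma, we can count close consecutive points as in \cite{El}, where
the idea is credited to Solymosi. Let $n\le CN^{1/d}$ be the number of hyperplanes.

\begin{proof}[Proof of parts (i) and (ii)]
Let a curve of $\Gamma$ contain $l\ge k$ points of $\P$, and consider the $l-1$ pairs
that are consecutive along it. Each hyperplane separates at most $s$ of these pairs,
so the distances between their cells add up to at most $sn$. Put $\rho=2sn/(k-1)$.
Fewer than $(k-1)/2$ of the distances exceed $\rho$. Hence the curve yields at least
$(l-1)/2\ge l/4$ members of $\Er$. Each member comes from at most $s$ curves. So the
number of incidences with $k$--rich curves is at most
\[
4s|\Er|=O(\rho^dn^d)=O(n^{2d}/k^d)=O(N^2/k^d).
\]
This is (ii), and division by $k$ gives (i).
\end{proof}

\begin{proof}[Proof of part (iii)]
Let $I$ be the number of incidences. Consecutive points are at distance at least 1,
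so a curve contains at most $sn+1$ points of $\P$. Thus $I=O(N^{1/d}M)$.

If $I\ge4M$, put $k=\lfloor I/(2M)\rfloor\ge2$. The curves that are not $k$--rich
carry at most $I/2$ incidences. By (ii) we get $I=O(N^2M^d/I^d)$, that is,
$I=O(N^{2/(d+1)}M^{d/(d+1)})$.
\end{proof}

\subsection{Straight lines}

For a finite set $\L$ of lines in $\R^d$ and $1\le e\le d$, let $D_e(\L)$ be the
maximum of $|\L_W|/\deg W$ over all irreducible $e$--dimensional varieties
$W\subset\mathbb C^d$. Here $\L_W$ is the set of lines of $\L$ contained in $W$. We
quote two results.

\begin{thm}[Walsh]\label{Walsh}
\begin{enumerate}[(a)]
\item {\rm\cite[Theorem 1.2, for lines]{Wa2}} The number of incidences between finite
sets $\P$ of points and $\L$ of lines in $\R^d$ is
\[
O\Bigl(|\L|+\sum_{e=1}^d|\P|^{2/(e+1)}\,|\L|^{(e-1)/(e+1)}\,D_e(\L)^{1/(e+1)}\Bigr).
\]
\item {\rm\cite[Theorem 1.5]{Wa1}} If $W\subset\mathbb C^d$ is an irreducible variety
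of dimension $e$, and $g$ is a real polynomial of degree $n\ge1$, then the real points
of $W$ meet $O(n^e\deg W)$ connected components of $\R^d\setminus\{g=0\}$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{Lines}]
Let $\P$ be the point set and $\L\ne\emptyset$ the set of $k$--rich lines. Since
$|\L|\le N^2$ and $N=O(n^d)$, the term $e=d$ settles the case of bounded $k$. So let
$k$ be at least twice the constant in Theorem~\ref{Walsh}(a). Put
\[
y=\max_{1\le e\le d}\bigl(D_e(\L)/k^{e+1}\bigr)^{1/2}.
\]
Suppose that every line of $\L'\subset\L$ contains at least $k$ points of
$\P'\subset\P$. Theorem~\ref{Walsh}(a) gives $k^{e+1}|\L'|^2=O(|\P'|^2D_e(\L))$ for
some $e$. Therefore
\begin{equation}\label{y}
|\L'|=O(y\,|\P'|).
\end{equation}
In particular $|\L|=O(yN)$, and it remains to bound $y$.

Let $e$ attain the maximum defining $y$. If $e=1$, then $D_1(\L)=1$ and $y=1/k$.
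Otherwise let $W$ attain $D_e(\L)$. Apply Theorem~\ref{Walsh}(b) to the product of
the equations of the $n$ hyperplanes. It shows that
$|\P\cap W|=O(\min\{N,n^e\}\deg W)$. Now \eqref{y}, applied to $\L_W$ and $\P\cap W$,
gives
\[
y^2k^{e+1}=D_e(\L)=O\bigl(y\min\{N,n^e\}\bigr).
\]
Hence $y=O(\min\{N,n^e\}/k^{e+1})$.
\end{proof}

\section*{Concluding remarks}

For $d\ge2$, the exponent 2 in Theorem~\ref{Squares} cannot be raised. Take the
product of a $(d-2)$--dimensional grid with a planar arrangement that contains a
polygon with $\Omega(n)$ sides. It has $\Omega(n^{d-2})$ cells with $\Omega(n)$ faces
each.

The Main Lemma bounds the average size of the neighborhood $B_\rho(\Cell)$, the set
of cells within distance $\rho$ of $\Cell$. The remaining problem of Elekes
\cite[Problem 3.4]{El} concerns the second moment. It asks whether every simple
arrangement of $n$ lines can be refined by $O(\sqrt n)$ new lines so that
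$\sum_\Cell|B_\rho(\Cell)|^2=O(\rho^4n^2)$. The answer is negative.

\begin{prop}
There are simple arrangements of $2n$ lines, with $n$ arbitrarily large, for which
every refinement by $O(\sqrt n)$ lines has
$\sum_\Cell|B_2(\Cell)|^2=\Omega(n^2\log n)$.
\end{prop}

\begin{proof}
Dualize Example~\ref{Grid} with $e=2$ and $n=a^2$. We get $n$ lines such that, for
each $2\le k\le\sqrt n$, there are $\Omega(n^2/k^3)$ points lying on at least $k$ of
them. Replace each line by its two parallels at a tiny distance $\varepsilon$, and
perturb to a simple arrangement. Each such point now lies in its own cell with at
least $2k$ edges.

The new lines cut only $O(n^{3/2})$ cells. So for each $2\le k\le n^{1/7}$ the
refinement still has $\Omega(n^2/k^3)$ cells with at least $2k$ edges. Writing
$\phi_1$ for the number of edges, we obtain
$\sum_\Cell\phi_1(\Cell)(\phi_1(\Cell)-1)^2=\Omega(n^2\log n)$.

Two cells at distance 2 have at most two common neighbors. Hence
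$|B_2(\D)|\ge\frac12\sum_\Cell(\phi_1(\Cell)-1)$, where $\Cell$ runs over the
neighbors of $\D$. Squaring and summing over $\D$ gives
$\sum_\D|B_2(\D)|^2\ge\frac14\sum_\Cell\phi_1(\Cell)(\phi_1(\Cell)-1)^2$.
\end{proof}

For sets that are far from proper, we have a sharp bound only for straight lines.

\begin{probl}
Let $N$ points of $\R^d$ be cut into singletons by $n$ hyperplanes, with $N$ much
smaller than $n^d$. How many $k$--rich curves can an $s$--admissible family contain?
\end{probl}

\end{document}
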